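# The levels and sublevels of quaternion and octonion algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which integers are levels, and which are sublevels, of quaternion and octonion division algebras. A positive integer is the level of a quaternion division algebra if and only if its binary expansion, with the last 1 changed to 0, has no two consecutive 1s. Thus 6 is a level, 7 is not, and the levels have density zero. For octonions, "two" becomes "three". We also determine all possible pairs (sublevel, level).

## 1. Introduction

The *level* $s(C)$ of a ring $C$ is the least $n$ such that $-1$ is a sum of $n$ squares. The *sublevel* $\underline s(C)$ is the least $n$ such that $0$ is a sum of $n+1$ squares of nonzero elements. Pfister proved that the finite levels of fields are exactly the powers of 2. The corresponding problem for quaternion division algebras goes back to Lewis [Lew]; see also the survey [H3].

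### Previous results

- Lewis [Lew] constructed quaternion algebras of levels $2^k$ and $2^k+1$. Krüskemper and Wadsworth [KW] constructed one of sublevel 3.
- Hoffmann [H1] showed that each interval $[2^k+2,\,2^{k+1}-1]$, $k\ge2$, contains a quaternion level, without determining its value. For example, 6 or 7 occurs.
- Hoffmann [H2] proved $\underline s\le s\le\underline s+1$ for quaternion algebras, extending results of Leep [Lee].
- Pumplün [P] obtained the octonion levels $2^k$ and $2^k+1$. O'Shea [O1] obtained octonion algebras of level and sublevel 6 and 7, and generalised Hoffmann's bounds. He conjectured that certain generic quaternion and octonion algebras have level and sublevel $n$, for every $n$.
- Flaut [F] realised every $n\le 2^e$ by a Cayley–Dickson algebra of dimension $2^e$. She records the quaternion and octonion problems as open.

To my knowledge, no specific integer other than $2^k$ and $2^k+1$ had been shown to be a quaternion level, and no positive integer had been excluded.

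### The result

Base fields have characteristic different from 2. Fix $e\ge2$ and put
$$d=2^e,\qquad \delta=d-1.$$
A *$d$-algebra* is a Cayley–Dickson algebra $(a_1,\dots,a_e)_F$, over any field $F$, whose norm form $\bigotimes_i\langle1,-a_i\rangle$ is anisotropic. The 4-algebras are the quaternion division algebras, and the 8-algebras are the octonion division algebras.

Let $T_d$ be the set of nonnegative integers whose binary expansion does not contain $e$ consecutive 1s. Let
$$S_d=\{\,n\ge1:\ n-2^{v_2(n)}\in T_d\,\},$$
where $v_2$ is the 2-adic valuation.

**Main Theorem.** *The finite levels of $d$-algebras are exactly the elements of $S_d$, and so are the finite sublevels. More precisely, the finite pairs $(\underline s,s)$ that occur are exactly:*

1. *$(n,n)$ with $n\in S_d$;*
2. *$(n,n+1)$ with $1\le n\in T_d$ and $n\notin\{3,7,15,31,\dots\}$.*

The quaternion levels are therefore
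$$1\text{–}6,\quad 8\text{–}12,\quad 16\text{–}22,\quad 24,\quad 32\text{–}38,\quad 40\text{–}44,\quad 48,\quad 64,\ \dots$$
The number of these below $2^k$ is $F_{k+3}-2$, where $F_j$ is the $j$th Fibonacci number. The octonion levels are
$$1\text{–}14,\quad 16\text{–}28,\quad 32\text{–}46,\quad 48\text{–}56,\quad 64,\ \dots$$
In particular, the conjecture of [O1] fails at $n=7$ for quaternions and at $n=15$ for octonions.

### Method

The starting point is the principle studied in O'Shea's *Multiples of Pfister forms* [O3], which goes back to Elman and Lam [EL]. When a multiple of a Pfister form becomes isotropic, so do its subforms of small codimension. In [O2] it is applied to the weak isotropy of a single quadratic form.

The equation $\sum c_i^2=0$ is a system of $d$ quadratic equations, but the principle extends to it. If a power $q\ge d$ of 2 divides the number of summands, then $q-1$ scalar variables can be deleted (§2). This produces all the gaps.

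In [O3], sharpness is proved using generic Pfister forms and signatures. We use a Pfister form whose slots are generic sums of squares, and replace signatures by Stiefel–Whitney classes on real points (§4). A solution that is too short would give a certain linear map between truncated polynomial rings, and §3 shows that no such map exists. Topology was first applied to levels by Dai, Lam and Peng [DLP]. Passing from function fields to real manifolds by resolution of singularities is familiar from work on real holomorphy rings, such as [K].

### Conventions

We use the following standard facts [Lam]: Witt cancellation; regular isotropic forms represent every scalar; isotropic Pfister forms are hyperbolic; and Pfister forms are *round*, meaning $\gamma\tau\cong\tau$ for each nonzero value $\gamma$ of $\tau$. We write $n\times\theta$ for the orthogonal sum of $n$ copies of $\theta$.

The letter $q$ always denotes a power of 2. Reading off binary digits gives, for $n\ge1$,
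$$
\begin{aligned}
n\notin T_d&\iff (n\bmod q)\ge q-q/d\ \text{ for some }q\ge d,\\
n\notin S_d&\iff (n\bmod q)> q-q/d\ \text{ for some }q\ge d.
\end{aligned}\tag{1}
$$

## 2. Shortening sums of squares

Let $C$ be a $d$-algebra over $F$. Then $C=F\oplus V$, the norm form is $\langle1\rangle\perp\nu$, and
$$(\lambda+p)^2=\lambda^2-\nu(p)+2\lambda p\qquad(\lambda\in F,\ p\in V).$$
In particular, nonzero elements have nonzero squares.

Write a tuple $(c_i)\in C^n$ as $(\xi,p)\in F^n\oplus(F^n\otimes V)$, and put $\nu(p)=\sum\nu(p_i)$. Then
$$\sum c_i^2=\bigl(\xi\cdot\xi-\nu(p)\bigr)+2\sum\xi_ip_i.\tag{2}$$
The last sum vanishes if and only if $p\in\xi^\perp\otimes V$.

Consider two conditions, each preserved when $n$ increases:

- $Z(n)$: some nonzero tuple in $C^n$ has $\sum c_i^2=0$.
- $Y(n)$: some tuple in $C^n$ has $\sum c_i^2=-1$.

Thus $s\le n$ means $Y(n)$, and $\underline s\le n$ means $Z(n+1)$. For quaternions, the first lemma is the theorem of [H2].

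**Lemma 2.1.** *$Z(n)$ implies $Y(n)$. Hence $\underline s\le s\le\underline s+1$.*

*Proof.* If $n\times\langle1\rangle$ is isotropic, it represents $-1$. Otherwise let $(\xi,p)$ be a solution of $Z(n)$. On the subspace $F\xi\oplus(\xi^\perp\otimes V)$, expression (2) is a regular $F$-valued quadratic form. This also holds when $\xi=0$. The form is isotropic, so it represents $-1$. ∎

**Lemma 2.2.** *Let $\tau$ be a Pfister form, let $E\cong\tau\otimes\theta$ be anisotropic, and let $k<\dim\theta$. Any $k$ vectors of $E$ are orthogonal to a subspace isometric to $\tau\otimes\theta'$, for some $\theta'$ of dimension $\dim\theta-k$.*

*Proof.* By induction and orthogonal projection, it suffices to treat one nonzero vector $v$. Let $\gamma$ be its value, and write $\theta=\langle b_1,b_2,\dots\rangle$. Then $\gamma=\sum b_i\tau(v_i)$. By roundness we may replace $b_i$ by $b_i\tau(v_i)$ whenever $v_i\ne0$. So we may assume $\theta\cong\langle\gamma\rangle\perp\theta'$. Writing $\tau=\langle1\rangle\perp\tau'$, Witt cancellation gives $v^\perp\cong\gamma\tau'\perp(\tau\otimes\theta')$. ∎

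**Proposition 2.3.** *Let $q\ge d$, and let $n$ be a positive multiple of $q$. Then $Z(n)$ implies $Y(n-q/d)$.*

*Proof.* Put $t=q/d$ and $\tau=t\times\langle1\rangle$. If $n\times\langle1\rangle$ is isotropic, then $s(F)$ is a power of 2 smaller than $n$. It is either smaller than $t$ or a multiple of $t$, so it is at most $n-t$. We may therefore assume that the standard bilinear form $\beta$ on $F^n$ is anisotropic.

Choose a basis $e_0=1,e_1,\dots,e_{d-1}$ of $C$. Write the given solution as $\mathbf c=\sum_k v_k\otimes e_k\in F^n\otimes C$. The equation says
$$\sum_{k,l}\beta(v_k,v_l)\,e_ke_l=0.\tag{3}$$
The left side is the sum of the squares of the coordinates of $\mathbf c$ in any orthonormal basis of $F^n$. Equation (3) remains true if we rescale $\beta$.

Apply Lemma 2.2 to the span of the first $q$ coordinates, which is $d\times\tau$, and to the projections of $v_1,\dots,v_{d-1}$ onto it. We obtain a subspace $U$ of that span which is similar to $\tau$ and orthogonal to $v_1,\dots,v_{d-1}$. Choose $0\ne\omega\in U$ such that the projection of $v_0$ onto $U$ lies in $F\omega$. Then
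$$\mathbf c\in(U^\perp\otimes C)\oplus F(\omega\otimes1).$$

The scalar $\gamma=\beta(\omega,\omega)$ is a nonzero sum of $q$ squares. Since $q\mid n$, roundness gives $\gamma\beta\cong\beta$. The space $(U,\gamma\beta)$ is similar to $\tau$ and represents $\gamma^2$, so it is isometric to $\tau$. By cancellation, $(U^\perp,\gamma\beta)$ has an orthonormal basis. Expanding $\mathbf c$ in this basis and the unit vector $\omega/\gamma$ gives a nontrivial relation
$$\lambda^2+c_1'^2+\dots+c_{n-t}'^2=0,\qquad\lambda\in F.$$
If $\lambda\ne0$, divide by $\lambda^2$. If $\lambda=0$, apply Lemma 2.1. ∎

The next lemma is known (see [Lee] and [F, Proposition 1.5]). We include its short proof.

**Lemma 2.4.** *If $n\ge4$ is a power of 2, then $Z(n)$ implies $Y(n-1)$.*

*Proof.* We may assume that $n\times\langle1\rangle$ is anisotropic. Let $(\xi,p)$ be a solution.

If $\xi\ne0$, rescale $\beta$ by $\xi\cdot\xi$. As above, $\xi^\perp$ then has an orthonormal basis, and we get $\lambda^2+\sum_{i<n}c_i'^2=0$ with $\lambda\in F^\times$.

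If $\xi=0$, the Pfister form $n\times(\langle1\rangle\perp\nu)$ is isotropic, hence hyperbolic. Its subform $(n-1)\times\nu$ has more than half its dimension. So this subform is isotropic and represents 1, which gives $Y(n-1)$. ∎

**Corollary 2.5.** *Finite levels and sublevels lie in $S_d$, and every finite pair $(\underline s,s)$ is on the list in the Main Theorem.*

*Proof.* Suppose that $n\notin S_d$ is the level or the sublevel. Then $Z(n+1)$ holds. By (1), there are $q\ge d$ and a multiple $n'$ of $q$ with $n'-q/d<n<n'$. Proposition 2.3 gives $\underline s\le s\le n'-q/d<n$, a contradiction.

If $\underline s=n\notin T_d$, the same argument gives $s\le n$. If $\underline s=n=2^k-1$ with $k\ge2$, Lemma 2.4 gives $s\le n$. Lemma 2.1 finishes the proof. ∎

## 3. An algebraic obstruction

Let $R=\mathbb F_2[a,b]$, graded by $\deg a=\delta-1$ and $\deg b=\delta$. The variables $x,y$ have degree 1. Put
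$$f(x)=x^\delta+ax+b.$$
Call a map $\varphi:R[y]/(y^n)\to R[x]/(x^m)$ *unital* if it is $R$-linear, preserves degrees, and has $\varphi(1)=1$. It need not be multiplicative.

**Proposition 3.1.** *Let $\sigma\ge1$. In each of the following cases, no unital map $R[y]/(y^n)\to R[x]/(x^m)$ carries the ideal $J$ into the ideal $(f(x)^{\sigma+1})$.*

| Case | Hypothesis | $n$ | $m$ | $J$ |
|---|---|---|---|---|
| A | $\sigma\in S_d$ | $\sigma$ | $\sigma+1$ | $(f(y)^n)$ |
| B | $\sigma\in T_d$ | $\sigma$ | $1$ | $(f(y)^n)$ |
| C | $\sigma\in T_d$, and $\sigma+1$ is not a power of 2 | $\sigma+1$ | $\sigma+1$ | $(f(y)^n,\ yf(y)^{n-1})$ |

The rest of this section is the proof. Suppose that such a map $\varphi$ exists.

### Step 1. A polynomial identity

The element $f(x)$ is not a zero divisor in $R[x]/(x^m)$, because its constant term is $b$. So there is a unique degree-preserving $R$-linear map $\psi$ with
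$$\varphi\bigl(f(y)^nc\bigr)=f(x)^n\psi(c)\quad\text{for all }c.$$
Put $N=\mathbb F_2[x,y]/(x^m,y^n)$. In $N[a,b]$ define
$$\Phi=\sum_{i<n}\varphi(y^i)\,y^{n-1-i},\qquad\Psi=\sum_{i<n}\psi(y^i)\,y^{n-1-i}.$$
Both are homogeneous of degree $n-1$. The value $\varphi(c)$ is the coefficient of $y^{n-1}$ in $\Phi c$, and likewise for $\psi$. Testing against $c=1,y,\dots,y^{n-1}$ gives
$$\Phi f(y)^n=\Psi f(x)^n.$$

Now put
$$z=x+y,\qquad u=f(x),\qquad v=f(y),\qquad w=a+\sum_{i=0}^{\delta-1}x^iy^{\delta-1-i}.$$
Then $N[a,b]$ is the polynomial ring $N[u,w]$, and $v=u+zw$.

We use the word *order* for total degree in the variables $u,w$. The word *degree* keeps its original meaning, so $\deg u=\delta$ and $\deg w=\delta-1$. Let $\Phi_l,\Psi_l$ be the components of order $l$. They still have degree $n-1$, and
$$\Phi_l\,v^n=\Psi_l\,u^n.\tag{4}$$
Since $u$ and $v$ are not zero divisors, $\Phi_l=0$ if and only if $\Psi_l=0$.

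### Step 2. Solving the identity

**Lemma 3.2.** *Suppose $\Phi_l\ne0$. There is an integer $r$ with $|r|\le l<n$ such that $q=2^{v_2(n+r)}$ satisfies $q>l+|r|$ and $q\ge2^{v_2(n)}$, and*
$$(\Phi_l,\Psi_l)=\begin{cases}(v^rG,\ u^rG)&\text{if }r\ge0,\\ (u^{|r|}G,\ v^{|r|}G)&\text{if }r<0.\end{cases}$$
*Here $G$ is homogeneous of order $l-|r|$, and $z^qG=0$. Every monomial $x^iy^j$ occurring in a coefficient of $G$ satisfies*
$$i+j\le n-1-\delta|r|-(\delta-1)(l-|r|).\tag{5}$$

*Proof.* Comparing degrees gives $(\delta-1)l\le n-1$, so $l<n$. Choose $n+r\in[n-l,n+l]$ with the largest 2-adic valuation. Then $q\ge 2^{v_2(n)}$. The integers $n+r\pm q$ are divisible by $2q$, so they lie outside the interval. Hence $q>l+|r|$.

Set $u=1$ in $\Phi_l$ and $\Psi_l$, obtaining $g,g'\in N[w]$ of $w$-degree at most $l$. With $\lambda=1+zw$, equation (4) reads $g\lambda^n=g'$. Since $(n+r)/q$ is odd,
$$\lambda^{n+r}\equiv1+z^qw^q\pmod{w^{2q}}.$$

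If $r\ge0$, then $g\lambda^{n+r}=g'\lambda^r$, and both $g$ and $g'\lambda^r$ have $w$-degree less than $q$. Comparing the terms of $w$-degree in $[0,q)$ and in $[q,2q)$ gives
$$g=g'\lambda^r,\qquad z^qg=0.$$
If $r<0$, the same comparison in $(g\lambda^{|r|})\lambda^{n+r}=g'$ gives
$$g'=g\lambda^{|r|},\qquad z^qg'=0.$$
As $\lambda$ is not a zero divisor, $z^q$ kills both $g$ and $g'$ in either case.

Suppose $r\ge0$, and let $\gamma w^k$ be the leading term of $g'$. Then $\gamma\in N$ has degree $n-1-\delta l+k$. So $z^r\gamma$ has degree at most $n-1-(\delta-2)l\le n-1$. In these degrees $N$ agrees with $(\mathbb F_2[x]/(x^m))[y]$, in which $z$ is monic in $y$. Hence $z^r\gamma\ne0$.

It follows that $g$ has $w$-degree $k+r$, so $k\le l-r$. Therefore $\Psi_l=u^rG$ for some $G$, and then $\Phi_l=v^rG$ and $z^qG=0$. For $r<0$, exchange $g$ and $g'$.

Finally, $G$ has degree $n-1-\delta|r|$, and $u,w$ both have degree at least $\delta-1$. This gives (5). ∎

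**Lemma 3.3.** *Let $\gamma\in N$ satisfy $z^q\gamma=0$, and let $x^iy^j$ occur in $\gamma$.*

1. *If $i+q<m$, then $j\ge q$ and $x^{i+q}y^{j-q}$ occurs in $\gamma$. Consequently $j\ge q\lfloor(m-1-i)/q\rfloor$.*
2. *If $m=1$, then $j\ge n-q$.*

*Proof.* For the first statement, inspect the coefficient of $x^{i+q}y^j$ in $(x^q+y^q)\gamma=0$, and iterate. For the second, note that $z=y$ when $m=1$. ∎

### Step 3. Cases A and B

Here $n=\sigma$. The map $\psi$ takes values in $(f(x))$, so $u$ divides every $\Psi_l$.

Since $\varphi(1)=1$, the element $\Phi$ does not lie in the ideal $(x,b)=(x,u)$. Choose $l$ with $\Phi_l\notin(x,u)$, and apply Lemma 3.2. Necessarily $r\ge0$ and $G\notin(x,u)$. Since $u$ divides $\Psi_l=u^rG$, we have $r\ge1$. Hence
$$\sigma\bmod q=q-r.$$
Because $G\notin(x,u)$, some monomial $y^j$ occurs in a coefficient of $G$. By (5),
$$j\le\sigma-1-\delta r.\tag{6}$$

*Case A.* Lemma 3.3(1) gives $j\ge q\lfloor\sigma/q\rfloor=\sigma-(q-r)$. Together with (6), this gives $dr<q$. So $q>d$ and $(\sigma\bmod q)>q-q/d$. By (1), this contradicts $\sigma\in S_d$.

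*Case B.* Lemma 3.3(2) and (6) give $\delta r<q$, that is, $(\sigma\bmod q)>(\delta-1)q/\delta$. But every $\sigma\in T_d$ satisfies
$$(\sigma\bmod q)\le(\delta-1)q/\delta\quad\text{for all }q.$$
For $q<d$ this follows from $(\sigma\bmod q)\le q-1$. For $q\ge d$, the $e$ binary digits of $\sigma$ just below the place $q$ are not all 1. So by induction
$$(\sigma\bmod q)\le(\delta-1)\frac qd+\Bigl(\sigma\bmod\frac qd\Bigr)\le(\delta-1)\frac qd\Bigl(1+\frac1\delta\Bigr)=\frac{(\delta-1)q}{\delta}.$$
This is the required contradiction.

### Step 4. Case C

Here $m=n=\sigma+1$. Put $t=2^{v_2(n)}$. The hypotheses give $t\le d/2$ and $t<n$.

*Claim. For $l\ge1$, both $\Phi_l$ and $\Psi_l$ are divisible by $x^ty^t$.*

Assume they are nonzero, and apply Lemma 3.2. Let $x^iy^j$ occur in a coefficient of $G$, and suppose $i<t$. Since $t$ divides both $n$ and $q$, we have $\lfloor(\sigma-i)/q\rfloor=\lfloor\sigma/q\rfloor$. Lemma 3.3(1) and (5) then give
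$$(\sigma\bmod q)\ge\sigma-j\ge\delta|r|+(\delta-1)(l-|r|).\tag{7}$$
Each possibility for $r$ leads to a contradiction.

- If $r<0$, then $\sigma\bmod q=|r|-1$, contradicting (7).
- If $r=0$, then $q=t$, so $\sigma\bmod q=t-1<\delta-1$, contradicting (7).
- If $r>0$, then $\sigma\bmod q=q-r-1$, and (7) gives $dr<q$. So $q>d$ and $r+1\le q/d$. Then $(\sigma\bmod q)\ge q-q/d$, contradicting $\sigma\in T_d$.

Thus $i\ge t$. Since $m=n$, the same argument with $x$ and $y$ exchanged gives $j\ge t$. This proves the claim.

For $l=0$, Lemma 3.2 gives $\Phi_0=\Psi_0\in N$ and $z^t\Phi_0=0$. By the claim,
$$\Phi\equiv\Phi_0\equiv\Psi\pmod{x^ty^t}.$$
Set $a=b=0$ in these congruences. Since $\varphi(1)=1$, the monomial $y^{n-1}$ occurs in $\Phi_0$. Repeated use of Lemma 3.3(1) shows that $x^{n-t}y^{t-1}$ occurs in $\Phi_0$, and hence in $\Psi|_{a=b=0}$. By the definition of $\Psi$,
$$\psi(y^{n-t})\not\equiv0\pmod{(a,b)}.\tag{8}$$

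Now use the second generator of $J$. There is a unique $R$-linear map $\chi$ with $\varphi(yf(y)^{n-1}c)=f(x)^n\chi(c)$. It satisfies $\chi(y^k)=0$ for $k\ge n-1$. Since $t<n$ and $t\le\delta$,
$$\psi(y^{n-t})=\chi\bigl(y^{n-t-1}f(y)\bigr)\equiv\chi\bigl(y^{n-t-1+\delta}\bigr)=0\pmod{(a,b)}.$$
This contradicts (8), and Proposition 3.1 is proved. ∎

## 4. The examples and their topology

Cohomology has coefficients in $\mathbb F_2$. We use the standard properties of Stiefel–Whitney classes and the Gysin sequence [MS]. The *Euler class* of a real vector bundle means its top Stiefel–Whitney class. It vanishes if the bundle has a nowhere zero section. Projective bundles parametrise lines.

### 4.1. Construction

Fix $\sigma\ge1$. Put $M=\sigma d$ and $B=(\mathbb P^M_{\mathbb R})^e$. Let $L_i\subset\mathcal O^{M+1}$ be the tautological line bundle of the $i$th factor, with the quadratic form induced by the sum of squares. Put
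$$\mathcal V=\bigoplus_{\emptyset\ne I\subset\{1,\dots,e\}}\ \bigotimes_{i\in I}L_i.$$
This bundle has rank $\delta$. Its induced quadratic form $\nu$ is positive definite at every real point.

At the generic point, the form on $L_i$ is $\langle A_i\rangle$, where $A_i=1+t_{i1}^2+\dots+t_{iM}^2$ in affine coordinates. So the generic fibre of $(\mathcal V,\nu)$ is the pure part of the Cayley–Dickson algebra
$$C=(-A_1,\dots,-A_e)_{\mathbb R(B)}.$$

For $m\in\{1,\sigma+1\}$, put $B_m=B\times\mathbb P^{m-1}$. Define a bundle $E_m$ on $B_m$ by
$$E_1=\mathcal V^{\oplus\sigma},\qquad E_{\sigma+1}=\Lambda\otimes\Lambda^\perp\otimes\mathcal V.$$
Here $\Lambda\subset\mathcal O^{\sigma+1}$ is the tautological bundle of $\mathbb P^\sigma$, and $\Lambda^\perp=\ker(\mathcal O^{\sigma+1}\to\Lambda^*)$. Each $E_m$ has rank $\sigma\delta$ and carries an induced quadratic form $\nu_m$, positive definite at real points.

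Let $X_m\subset\mathbb P(\mathcal O\oplus E_m)$ be the closure of the generic fibre of the quadric bundle $\lambda^2=\nu_m(p)$. It is an integral projective variety. It is a smooth quadric bundle over the open set where $\nu_m$ is nondegenerate, and this set contains $B_m(\mathbb R)$. Thus $X_m(\mathbb R)$ is the unit sphere bundle of $E_m$ over $B_m(\mathbb R)$. It is a closed connected manifold consisting of smooth points.

Put
$$K_m=\mathbb R(X_m),\qquad C_m=C\otimes_{\mathbb R(B)}K_m.$$
The field $K_m$ is formally real, because $X_m$ has a smooth real point. The $A_i$ are sums of squares, so the norm form of $C_m$ is anisotropic. Hence $C_m$ is a $d$-algebra.

**Lemma 4.1.** *The algebra $C_1$ satisfies $Y(\sigma)$, and $C_{\sigma+1}$ satisfies $Z(\sigma+1)$.*

*Proof.* The generic point of $X_1$ gives pure elements with $\sum_{i=1}^\sigma\nu(p_i)=1$, so $\sum p_i^2=-1$. The generic point of $X_{\sigma+1}$ gives $\xi\ne0$ and $p\in\xi^\perp\otimes V$ with $(\xi\cdot\xi)\nu(p)=1$. By (2), the tuple $(\xi,(\xi\cdot\xi)p)$ solves $Z(\sigma+1)$. ∎

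### 4.2. Cohomology

Let $P=\mathbb F_2[\alpha_1,\dots,\alpha_e]$. Send $\alpha_i$ to $w_1(L_i)$, and $x$ to the first Stiefel–Whitney class of the tautological bundle on $\mathbb P^{m-1}(\mathbb R)$. The resulting map
$$P[x]/(x^m)\longrightarrow H^*(B_m(\mathbb R))$$
is an isomorphism in degrees at most $M$. Put
$$\alpha_I=\sum_{i\in I}\alpha_i,\qquad\tilde f(y)=\prod_{I\ne\emptyset}(y+\alpha_I),\qquad b=\tilde f(0),$$
and, for $n\ge1$,
$$\varepsilon_n(y)=\prod_{I\ne\emptyset}\frac{(y+\alpha_I)^n-y^n}{\alpha_I}\in P[y].$$
Then $\varepsilon_n$ is homogeneous of degree $(n-1)\delta$, and
$$b\,\varepsilon_n(y)\equiv\tilde f(y)^n\pmod{y^n}.\tag{9}$$

**Lemma 4.2.** *Let $W$ be a manifold with a map to $B(\mathbb R)$. Let $H$ be a line subbundle of the trivial bundle $\mathbb R^n$ on $W$, and put $h=w_1(H)$. Then $h^n=0$, and the Euler class of $H\otimes H^\perp\otimes\mathcal V$ is $\varepsilon_n(h)$.*

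*Proof.* We have $(H\otimes H^\perp)\oplus\mathbb R\cong H^{\oplus n}$. So $h^n=0$, and $w_i(H\otimes H^\perp)=\binom nih^i$. Tensoring $H\otimes H^\perp$ with a line bundle of class $\alpha_I$ gives a bundle with Euler class $\sum_{i<n}\binom nih^i\alpha_I^{n-1-i}$. Now multiply over $I$. ∎

Consequently $E_m$ has Euler class $\varepsilon_{\sigma+1}(x)$ for both values of $m$. For $m=1$ this reads $\varepsilon_{\sigma+1}(0)=b^\sigma$. Since $\sigma<\sigma\delta-1$, the Gysin sequence shows that the ring homomorphism
$$\kappa:P[x]/(x^m)\longrightarrow H^*(X_m(\mathbb R))$$
has two properties:

- **(G1)** It is surjective in degrees at most $\sigma$.
- **(G2)** In degrees at most $M$, its kernel coincides with the ideal $(\varepsilon_{\sigma+1}(x))$.

### 4.3. From a solution to a unital map

**Proposition 4.3.** *Let $n\le\sigma+1$, and let $(c_1,\dots,c_n)$ be a nonzero tuple in $C_m$ with $\sum c_i^2=0$. Then there is a unital map*
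$$\varphi:R[y]/(y^n)\to R[x]/(x^m)$$
*carrying $(f(y)^n)$ into $(f(x)^{\sigma+1})$. If $c_n\in K_m$, then $\varphi$ also carries $(yf(y)^{n-1})$ into $(f(x)^{\sigma+1})$.*

*Proof.* Write $X=X_m$. Note that $n\ge2$, since nonzero elements have nonzero squares.

*Resolving the solution.* The tuple defines a rational map $X\dashrightarrow\mathbb P(\mathcal O^n\oplus\mathcal V^n)$ over $B$. By Hironaka's resolution of singularities [Hi], applied to the closure of its graph, there is a birational morphism $\pi:X'\to X$, with $X'$ smooth and projective, on which this map becomes a morphism. By (2), its image lies in the closed subvariety
$$\xi\cdot\xi=\nu(p),\qquad\sum\xi_ip_i=0.\tag{10}$$
Pulling back the tautological bundle gives a real line bundle $H\subset\mathbb R^n\oplus\mathcal V^n$ on $X'(\mathbb R)$. Each of its vectors $(\xi,p)$ satisfies (10). Put $h=w_1(H)$.

*Relations satisfied by $h$.* The form $\nu$ is positive definite. So, by (10), a nonzero vector of $H$ has both $\xi\ne0$ and $p\ne0$. The first projection therefore embeds $H$ in $\mathbb R^n$. The second gives a nowhere zero section of
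$$\operatorname{Hom}(H,H^\perp\otimes\mathcal V)\cong H\otimes H^\perp\otimes\mathcal V.$$
Lemma 4.2 yields
$$h^n=0,\qquad\varepsilon_n(h)=0.\tag{11}$$

Suppose that $c_n\in K_m$. Then $p_n=0$ on $H$. Cover $X'(\mathbb R)$ by the two open sets $\{\xi_n\ne0\}$ and $\{(\xi_1,\dots,\xi_{n-1})\ne0\}$. On the first, $H$ is trivial, so $h$ restricts to zero. On the second, $H$ embeds in $\mathbb R^{n-1}$, while $p$ is still nonzero and satisfies $\sum_{i<n}\xi_ip_i=0$. So $\varepsilon_{n-1}(h)$ restricts to zero there. If two classes vanish respectively on two open sets that cover a space, their cup product is zero. Hence in this case
$$h\,\varepsilon_{n-1}(h)=0.\tag{12}$$

*Pushing forward.* The map $X'(\mathbb R)\to X(\mathbb R)$ is a map of closed manifolds of equal dimension, with connected target. It is a diffeomorphism over a nonempty open set, because $\pi$ is birational and $X(\mathbb R)$ is Zariski dense. So it has degree 1 modulo 2. Poincaré duality and the projection formula give a degree-preserving $P$-linear map
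$$\pi_*:H^*(X'(\mathbb R))\to H^*(X(\mathbb R)),\qquad\pi_*(1)=1.$$

By (G1), we can choose a degree-preserving $P$-linear map
$$\tilde\varphi:P[y]/(y^n)\to P[x]/(x^m)$$
with $\tilde\varphi(1)=1$ and $\kappa\tilde\varphi(y^i)=\pi_*(h^i)$ for $i<n$. Then $\kappa\tilde\varphi(c)=\pi_*(c(h))$ for every $c$.

For $i<n$, the element $y^i\varepsilon_n(y)$ has degree at most $(n-1)d\le M$. By (11) and (G2), $\tilde\varphi$ sends it into $(\varepsilon_{\sigma+1}(x))$. Multiplying by $b$ and using (9) gives
$$\tilde\varphi\bigl(y^i\tilde f(y)^n\bigr)\in\bigl(\tilde f(x)^{\sigma+1}\bigr).\tag{13}$$
If $c_n\in K_m$, use (12) and the congruence $by\varepsilon_{n-1}(y)\equiv y\tilde f(y)^{n-1}\pmod{y^n}$. In the same way we get
$$\tilde\varphi\bigl(y^{i+1}\tilde f(y)^{n-1}\bigr)\in\bigl(\tilde f(x)^{\sigma+1}\bigr).\tag{14}$$

*Passing from $P$ to $R$.* The roots of $y\tilde f(y)$ form an $\mathbb F_2$-vector space, so this polynomial is additive:
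$$y\tilde f(y)=y^d+\sum_{i=0}^{e-1}D_i\,y^{2^i},\qquad\deg D_i=d-2^i.$$
The $D_i$ are the Dickson invariants, and $D_0=b$. Each $\alpha_j$ is a root, so $P$ is finite over $D=\mathbb F_2[D_0,\dots,D_{e-1}]$. Thus the $D_i$ form a homogeneous system of parameters of the polynomial ring $P$. It follows that they are algebraically independent, and that $P$ is free over $D$ with a homogeneous basis containing 1.

Define $\rho:P\to R$ by taking the coefficient of the basis element 1 and then applying the ring homomorphism
$$D\to R,\qquad D_0\mapsto b,\quad D_1\mapsto a,\quad D_i\mapsto0\ \ (i\ge2).$$
The map $\rho$ is $D$-linear and preserves degrees. Applied coefficientwise, it sends 1 to 1 and $\tilde f$ to $f$.

Put $\varphi(y^i)=\rho(\tilde\varphi(y^i))$ and extend $R$-linearly. Then $\varphi$ is unital, and $\rho\tilde\varphi(c)=\varphi(\rho c)$ for $c\in D[y]$. Since $\tilde f$ has coefficients in $D$, applying $\rho$ to (13) and (14) gives the assertions. ∎

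## 5. Proof of the Main Theorem

By Corollary 2.5, it remains to realise each listed pair. For a given $\sigma\ge1$, let $C_1$ and $C_{\sigma+1}$ be the algebras of §4.1.

**The pair $(\sigma,\sigma)$ for $\sigma\in T_d$.** The algebra $C_1$ satisfies $Y(\sigma)$. By Propositions 4.3 and 3.1(B), it does not satisfy $Z(\sigma)$. Hence $\sigma\le\underline s\le s\le\sigma$.

**The pair $(\sigma,\sigma)$ for $\sigma\in S_d\setminus T_d$.** By (1), there is $q\ge d$ dividing $\sigma+q/d$. The algebra $C_{\sigma+1}$ satisfies $Z(\sigma+1)$, hence $Z(\sigma+q/d)$. By Proposition 2.3 it satisfies $Y(\sigma)$. By Propositions 4.3 and 3.1(A), it does not satisfy $Z(\sigma)$. Again $\underline s=s=\sigma$.

**The pair $(\sigma,\sigma+1)$ for $\sigma\in T_d$ with $\sigma+1$ not a power of 2.** The algebra $C_{\sigma+1}$ has $\underline s\le\sigma$. If it satisfied $Y(\sigma)$, there would be a solution of $Z(\sigma+1)$ with last entry 1. Propositions 4.3 and 3.1(C) exclude this. So $s\ge\sigma+1$, and Lemma 2.1 gives $(\underline s,s)=(\sigma,\sigma+1)$.

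**The pair $(1,2)$.** Take the algebra $(2,t_2,\dots,t_e)$ over $F=\mathbb Q(t_2,\dots,t_e)$. The forms $\langle1,2\rangle$ and $\langle1,-2\rangle$ are anisotropic over $\mathbb Q$. By Springer's theorem on residue forms [Lam, VI.1], both $\langle1\rangle\perp\nu$ and $\langle1\rangle\perp-\nu$ are anisotropic over $F$. So this is a $d$-algebra. A square root of $-1$ would have to be scalar or pure, so there is none.

The standard generators $i,j$, with $i^2=2$ and $j^2=t_2$, satisfy $j^2+(j+ij)^2=0$. Hence $\underline s=1$, and $s=2$ by Lemma 2.1. ∎
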